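\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Driven two-species annihilation with exclusion\\ in dimensions two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the reaction $A+B\to\emptyset$ on $\Z^d$, where particles of the same type exclude each other and both types have the same drift along a coordinate axis. The initial state is i.i.d., with equal densities of the two types. In 1995 Ispolatov, Krapivsky and Redner predicted that the density decays as $t^{-1/2}$ for $d=2$, as $t^{-3/4}$ for $d=3$, and as $t^{-1}$ for $d\ge4$.

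We prove this prediction, with upper and lower bounds that match up to constants, for every $d\ge2$, every strength of the drift and every initial density. In particular, there is no logarithmic correction in dimension two, which is the critical dimension for the drift. The earlier results for exclusion without drift rely on self-duality, which the drift destroys. We instead add low-priority particles to the system and control the entropy of the enlarged system.
\end{abstract}

\section{Introduction}

\subsection{Model and motivations}

Each site of $\Z^d$ is empty or holds one particle, of type $A$ or $B$. Every particle attempts jumps by $e_1$ at rate $p_+$, by $-e_1$ at rate $p_-$, and by each of $\pm e_2,\ldots,\pm e_d$ at rate $p_\perp$. We assume $p_+>p_-\ge0$ and $p_\perp>0$, and write $v=p_+-p_-$. If the target site is empty, the particle moves there. If it holds a particle of the same type, nothing happens. If it holds a particle of the other type, both particles disappear. Initially the sites are independent, and each type is present with probability $\rho_0\in(0,1/2]$. We are interested in the density $\rho(t)$ of either type at time $t$.

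For independent random walks, Bramson and Lebowitz \cite{BL} proved that the density is of order $t^{-\min(d,4)/4}$. For symmetric exclusion ($v=0$) the corresponding results are due to Belitsky \cite{Be1,Be2}; the upper bound was extended to correlated initial states in \cite{BCP}. One might expect a common drift to disappear in a moving frame. Janowsky \cite{J} found by simulation that, in the presence of exclusion, it does not: for $d=1$ the exponent changes from $1/4$ to $1/3$. Ispolatov, Krapivsky and Redner \cite[eq.~(14)]{IKR} explained this by a scaling argument, and predicted
$$
\rho(t)\asymp t^{-(d+1)/6}~~(d\le2),\qquad \rho(t)\asymp t^{-d/4}~~(2<d\le4),\qquad \rho(t)\asymp t^{-1}~~(d>4).
$$
Their planar ``NES model'' is the case $p_+=p_\perp$, $p_-=0$. See \cite{PT} for recent numerical and field-theoretic work. To our knowledge, no rate of decay has been proved for the model with drift in any dimension $d\ge2$. We prove the prediction in all these dimensions.

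Dimension two is the delicate case. In the moving frame, the local density $u$ of $A$ minus $B$ formally satisfies $\partial_tu=v\,\partial_1(u|u|)+\mbox{diffusion}$, with white noise as initial condition. For $d=2$ this problem is scale invariant, so the nonlinear term does not weaken with time. Moreover, the planar asymmetric exclusion process is logarithmically superdiffusive in equilibrium \cite{Yau}. A scaling argument therefore cannot rule out a logarithmic correction.

\subsection{Setup}

A state is $\eta=(\eta_x)$, where the {\em charge} $\eta_x$ is $1$ for $A$, $-1$ for $B$, and $0$ for an empty site. Put $A_x=\mathbf 1\{\eta_x=1\}$ and $B_x=\mathbf 1\{\eta_x=-1\}$. We identify $0$-$1$ configurations with sets.

Each directed edge carries an {\em $A$-bell} and a {\em $B$-bell}. These are independent Poisson processes, which trigger the jump attempts of the two types. A direct check shows that each ring preserves the coordinatewise order of states and the total charge. Comparing two states with their maximum and minimum, we see that a ring cannot increase the $\ell^1$ distance between them.

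A $0$-$1$ configuration $\zeta$ {\em follows the $A$-bells} if it evolves as the exclusion process driven by them. The Bernoulli product measures $\nu_k$ are stationary for this process \cite{Lig}. The inclusion $\zeta\supset A$ is preserved. If $\xi$ also follows the $A$-bells, then $|\zeta\setminus\xi|$ and $|A\setminus\xi|$ never increase.

Let $\Delta$ be the lattice Laplacian with weight $p_-$ in direction $1$ and weight $p_\perp$ in the other directions. Writing $\cl$ for the generator, we have
\begin{align}
\cl\zeta_x&=\Delta\zeta_x+v\big(j_{x-e_1}(\zeta)-j_x(\zeta)\big), & j_x(\zeta)&=\zeta_x(1-\zeta_{x+e_1}),\label{gen1}\\
\cl\eta_x&=\Delta\eta_x+v(\eta_{x-e_1}-\eta_x)+v(w_x-w_{x-e_1}), & w_x&=A_xA_{x+e_1}-B_xB_{x+e_1}.\label{gen2}
\end{align}

The constants $c$, $C$, and those implied by $\lesssim$, depend only on the model parameters unless stated otherwise. We write $\av{\cdot}$ for the time average over $[t,2t]$. For $R\ge1$ let $\Lambda_R=\{0,\ldots,\lfloor R\rfloor-1\}^d$. The average of $\zeta$ over a set $\Lambda$ is $\bar\zeta(\Lambda)$, and $\bar\zeta_R=\bar\zeta(\Lambda_R)$.

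\subsection{Overview of results and paper structure}

Section~\ref{sec-upper} states the main result, Theorem~\ref{th-main}, and proves the upper bound. The proof is an induction over dyadic times, in which two kinds of estimates support each other. If the particle counts in large boxes have small variance, then dense regions dissolve (Lemma~\ref{lem-tail}) and the density drops (Lemma~\ref{lem-annih}). Conversely, the dynamics can add to the variance only through collisions between particles (Lemma~\ref{lem-var}), and collisions are rare at low density. For $d=2$ these two estimates just fail to close. The missing gain comes from the drift itself, which stretches dense regions faster than diffusion does (Lemma~\ref{lem-drift}).

Section~\ref{sec-lower} contains the lower bound. In Section~\ref{sec-disc} we compare the method with earlier work and list some questions that remain.

\section{Main result and the upper bound}\label{sec-upper}

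\subsection{Definitions, basic properties and main result}

Let $V(t)$ be the smallest $V\ge1$ with the following property: $\Var F(\eta(s))\le V\|\varphi\|_2^2$ whenever $s\le t$, $\varphi\ge0$ has finite support, and
\begin{equation}\label{lip}
|F(\eta)-F(\eta')|\le\sum_x\varphi_x|\eta_x-\eta'_x|\quad\mbox{for all }\eta,\eta'.
\end{equation}
For example, $\Var\bar A_R\lesssim VR^{-d}$.

\begin{thm}\label{th-main}
Let $d\ge2$ and $\alpha=\min(d,4)/4$. For all $t\ge1$:

(i) $\rho(t)\le Ct^{-\alpha}$ and $V(t)\le C$;

(ii) $\rho(t)\ge ct^{-\alpha}$.
\end{thm}

Let $\pi(s)$ be the probability that, at time $s$, the origin and one of its neighbors hold particles of the same type. Let $\tau_\ell(s)\le\pi(s)$ be the probability that, in addition, a third particle is within distance $\ell$ of the origin. The proof of part (i) also yields the following bound, which is needed for part (ii).

\begin{lem}\label{lem-pair}
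For $t\ge1$ we have $\av\pi\lesssim t^{-\beta}$, where $\beta=1$ for $d=2$, $\beta=5/4$ for $d=3$, and $\beta=8/5$ for $d\ge4$.
\end{lem}

Except in Section~\ref{sec-fluct}, we work on the torus $(\Z/N\Z)^d$. We fix a time horizon, take $N$ large in terms of it, and obtain constants that depend on neither. Expectations of local functions converge as $N\to\infty$, so the bounds pass to $\Z^d$. In statements about $t\to\infty$, the limit $N\to\infty$ is taken first.

A {\em field} is a random $0$-$1$ configuration with a translation invariant law. All couplings are translation invariant. We regard $\eta=(A,B)$ as a field with two layers. For a field $\zeta$ with law $P$, define
$$
H(\zeta|k)=N^{-d}\sum_\sigma P(\sigma)\log\frac{P(\sigma)}{\nu_k(\sigma)},\qquad
D(\zeta)=\sum_{i=1}^d\sum_\sigma\Big(\sqrt{P(\sigma^{0,e_i})}-\sqrt{P(\sigma)}\Big)^2,
$$
where $\sigma^{x,y}$ is $\sigma$ with the values at $x$ and $y$ exchanged. For two layers, $\nu_k$ is the product measure on both, and $D$ is the sum of the terms for exchanges in each layer. Directly from the definition,
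\begin{equation}\label{level}
H(\zeta|a)\le H(\zeta|b)+N^{-d}\,\E|\zeta|\,\log(b/a),\qquad a\le b.
\end{equation}

A {\em cover} at time $t$ is a field $\zeta$ coupled with $\eta(t)$ so that $\zeta\supset A(t)$. Put
$$
\ch(t,k)=\min_{\mbox{\scriptsize covers }\zeta}H(\zeta|k),\qquad
\ce(t,k)=\int_k^1\ch(t,a)\,da,\qquad
\mu(t,k)=\min_{\xi\sim\nu_k}\pr\{0\in A(t)\setminus\xi\},
$$
where the last minimum is over couplings. All three are $0$ for $k\ge1$. Clearly $\ch(t,k)\le\log(1/k)$, so $\ce\le1$.

Letting $\zeta$ and $\xi$ follow the $A$-bells shows that the three quantities are non-increasing in $t$. Adding independent particles to $\zeta$ shows that $\ch$ is non-increasing in $k$. Finally, if $S$ is binomial$(n,a)$, then $\E(S-2na)_+\le\E e^{S-2na}\le e^{-na/4}$. Hence, at any time $s\ge t$,
\begin{equation}\label{chern}
\E(\bar A_R-2a)_+\le\mu(t,a)+|\Lambda_R|^{-1}e^{-a|\Lambda_R|/4}.
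\end{equation}

\subsection{Coupling constructions}

\subsubsection{Coupling of a field with Bernoulli fields}\label{sec-seq}

This is a sequential coupling of the kind used by Marton \cite{Ma}. Order the sites lexicographically; if there are two layers, the whole $A$-layer comes first. Let $\theta_x$ be the conditional probability that $\zeta_x=1$, given the earlier sites. We can write $\zeta_x=\mathbf 1\{U_x\le\theta_x\}$ with i.i.d.\ uniform $U_x$. Define
$$
\xi^a_x=\mathbf 1\{U_x\le a\},\qquad m_\zeta(a)=N^{-d}\sum_x\E(\theta_x-a)_+ .
$$
A uniform random shift makes the coupling translation invariant. The fields $\xi^a\sim\nu_a$ increase with $a$, and $\zeta\setminus\xi^a$ has density $m_\zeta(a)$.

The relative entropy of two Bernoulli laws is $h(\theta|k)=\int_k^\theta\frac{\theta-a}{a(1-a)}\,da$. For $\theta\ge2k$ it satisfies
$h(\theta|2k)\le\theta\log\frac{\theta}{2k}\le2\int_k^\theta\frac{\theta-a}a\,da$.
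The chain rule and convexity of relative entropy now give
\begin{equation}\label{seq}
\int_k^1\! m_\zeta(a)\frac{da}a\le H(\zeta|k),\quad
H(\zeta\cup\xi^{2k}|2k)\le2\!\int_k^1\! m_\zeta(a)\frac{da}a,\quad
H(\zeta|2k)\lesssim k+\!\int_k^1\! m_\zeta(a)\frac{da}a ,
\end{equation}
where $k<1/2$ in the second bound and $k\le1/4$ in the third. The first bound implies $m_\zeta(2k)\le2H(\zeta|k)$. In particular, a one-layer field has density at most $2k+2H(\zeta|k)$. Together with \eqref{level}, this yields
\begin{equation}\label{conv}
\mu(t,2k)\le2\ch(t,k),\qquad \ch(t,a)\lesssim\ch(t,b)+b\quad\mbox{for }a\le b\le200a,~b<1/2.
\end{equation}

\subsubsection{Covers with births and delayed removals}\label{sec-cover}

A cover consists of the true $A$-particles and of {\em low-priority} particles $\zeta\setminus A$, which do not affect them. Priority classes are standard for exclusion processes. We keep account of the low-priority class through its entries and removals, as is done for a different model in \cite[Section 2.2]{BS}.

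Fix $k\le1/4$, $\epsilon\le1/2$, and a cover $\zeta$ at time $t$. During $[t,2t]$ let $\zeta$ follow the $A$-bells, with two additions. First, each site has a birth bell of rate $k/t$, which fills it if it is empty. Second, each {\em removable} particle is deleted at rate $1/(\epsilon t)$. The removable particles form a subset of $\zeta\setminus A$, specified in each application. We call this the {\em $(k,\epsilon)$-dynamics}. It keeps $\zeta$ a cover. The purpose of the births is to keep the entropy cost of a removal bounded.

\subsection{Auxiliary lemmas}

The first two lemmas adapt the entropy method of \cite{GPV} to low densities.

\begin{lem}\label{lem-ent}
(i) Let $\zeta(s)$ be a field that is a function of a finite Markov chain driven by the bells. Suppose each layer follows its bells, except at certain rings that have mean rate $r(s)$ per site. Suppose these rings change $\zeta$ only on the ringing edge and reduce $|\zeta|$ by $n\in\{1,2\}$. Then for $k\le1/2$ and $\lambda\ge0$,
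$$
\frac{d}{ds}H(\zeta(s)|k)+cD(\zeta(s))\le(\lambda+2)r(s)+Ck^ne^{-\lambda}.
$$
(ii) Under the $(k,\epsilon)$-dynamics, $t\av{D(\zeta)}\lesssim H(\zeta(t)|k)+r\log(1/\epsilon)$, where $r$ is the mean total number of removals per site.
\end{lem}

{\em Proof.} (i) Let $f=P/\nu_k$. The derivative of $N^dH$ is $\E\,\cl\log f(\zeta)$. For an ordinary ring, which takes $\zeta$ to its exclusion update $\Phi\zeta$, use $\log z\le2(\sqrt z-1)$. Extending the resulting sum of the terms $2(\sqrt{f(\Phi\zeta)/f(\zeta)}-1)$ to all rings costs at most $2$ per exceptional ring. Since $\nu_k$ is stationary, the extended sum has mean
$$
-\sum_{\rm bells}(\mbox{rate})\;\nu_k\big[(\sqrt{f\circ\Phi}-\sqrt f)^2\big]\le-cN^dD.
$$
For an exceptional ring $\zeta\to\zeta'$, use $\log z\le\lambda+e^{-\lambda}z$. We have $P(\zeta)f(\zeta')/f(\zeta)\le(2k)^nP(\zeta')$, and each $\zeta'$ has boundedly many preimages for a given bell. Summing gives (i).

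(ii) Use the reference measure $\nu_{k(s)}$, where $k(t)=k$ and $k'(s)=(1-k(s))k/t$, so that $k(s)\le2k$. The jumps contribute at most $-cN^dD$, as before. For $\sigma$ with $\sigma_x=0$, put $z=f(\sigma\cup x)/f(\sigma)$. Let $P(\sigma)y$ be the probability flow from $\sigma\cup x$ to $\sigma$ caused by removals; then $y\le4kz/(\epsilon t)$. Births, removals and the change of the reference measure at $x$ together contribute at most
$$
\sum_\sigma P(\sigma)\Big[\frac kt(\log z-z+1)+y\log\frac1z\Big].
$$
(Terms with $P(\sigma)=0$ are non-positive and are omitted.) If $z\le\epsilon/8$, then $y\le k/(2t)$ and the bracket is negative. Otherwise it is at most $y\log(8/\epsilon)$. Summing over $x$ and integrating over time gives (ii). $\Box$

\medskip
Apply (i) to $\eta$, with $n=2$, $r=-\rho'$ and $\lambda=\log(2+kt)$. If $\rho(t)\le k\le1/2$ and $t\le s\le s'\le2t$, we obtain
\begin{equation}\label{ent}
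H(\eta(s')|k)+c\int_s^{s'}D(\eta)\le H(\eta(s)|k)+Ck\log(2+kt).
\end{equation}

Let $\gamma(R)=\log(2R)$ if $d=2$, and $\gamma(R)=1$ if $d\ge3$. Part (iii) of the next lemma is in the spirit of Dyson's bound for the hard-sphere Bose gas \cite{Dy}.

\begin{lem}\label{lem-move}
(i) Let $\Lambda$ lie in the same layer as $x$, within distance $CR$ of it. Let $g$ take values in $[0,1]$ and be invariant under the exchange of $x$ with any $y\in\Lambda$. Then each of $\E[g\zeta_x]$ and $\E[g\bar\zeta(\Lambda)]$ is at most twice the other plus $CR^2D(\zeta)$.

(ii) $m_\zeta(2a)\lesssim\E(\bar\zeta_R-a)_++R^2D(\zeta)+R/N$, where the first term is summed over layers.

(iii) Let $\zeta=(A,B)$ and $g=A_0\mathbf 1\{|A\cap[-R,R]^d|\le n\}$. Let $x$ be the origin of the $B$-layer or the site $e_i$ of the $A$-layer, and $\Lambda=x+\Lambda_R$. Then (i) holds with the error term $Cn\gamma(R)D(\eta)$.
\end{lem}

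The term $R/N$ is negligible for our choice of $N$, and we omit it from now on.

\medskip
{\em Proof.} (i) The exchange of $x$ and $y$ is a product of nearest-neighbor exchanges, which uses each edge of a shortest path at most twice. Each factor moves $\sqrt P$ by at most $\sqrt D$ in $\ell^2$. Hence $|\sqrt{\E g\zeta_x}-\sqrt{\E g\zeta_y}|\lesssim R\sqrt D$. Square and average over $y$.

(ii) For all but a fraction $O(R/N)$ of the sites $x$, the box $\Lambda=x+e_1+\Lambda_R$ comes after $x$ in the order. Apply (i) with $g=\mathbf 1\{\theta_x>2a\}$:
$$
\E[g\theta_x]=\E[g\zeta_x]\le2a\,\E g+2\E(\bar\zeta_R-a)_++CR^2D.
$$

(iii) For an edge $e$ of $\Lambda$, let $\delta_e^2=\sum_\sigma g(\sigma)(\sqrt{P(\sigma^e)}-\sqrt{P(\sigma)})^2$ and $l_e=1+\mbox{dist}(e,x)$. Join $x$ to each $y\in\Lambda$ by a shortest path that stays within bounded distance of the straight segment. The fraction of paths that use $e$ is $O(l_e^{1-d})$. Along each path, $\sum l_e^{1-d}\lesssim\gamma(R)$. Since $g$ is invariant under all exchanges in $\Lambda$,
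$$
\big(\sqrt{\E g\zeta_x}-\sqrt{\E g\zeta_y}\big)^2\le4\Big(\sum_{e\in\rm path}\delta_e\Big)^2\lesssim\gamma(R)\sum_{e\in\rm path}l_e^{d-1}\delta_e^2 .
$$
The average over $y$ is $\lesssim\gamma(R)\sum_e\delta_e^2$. Translate each $e$ to the origin. In any configuration, at most $n$ of the resulting translates of $g$ are non-zero, so $\sum_e\delta_e^2\le nD(\eta)$. $\Box$

\begin{lem}\label{lem-var}
Suppose that, for each $s\le t$, either $\ell(s)=1$ or $1\le\ell(s)\le t-s$. If $F$ satisfies \eqref{lip}, then
$$
\Var F(\eta(t))\lesssim\|\varphi\|_2^2\Big(1+\int_0^t\big[\ell(s)^{-1/2}\pi(s)+\tau_{\ell(s)}(s)\big]ds\Big).
$$
In particular, $V(t)\lesssim1+\int_0^t\pi$.
\end{lem}

{\em Proof.} Let $h(\eta)=h_s(\eta)=\E[F(\eta(t))\,|\,\eta(s)=\eta]$, so that $(\partial_s+\cl)h=0$.

We begin with a general bound. Suppose a translation covariant rule assigns to $\eta(s)$ and each site $x$ a weight $g_x\ge0$, two states $\sigma^x,\tilde\sigma^x$, and a coupling of the processes started from them at time $s$. Let $\kappa_{xy}$ be the expected absolute difference of these processes at site $y$ and time $t$, and let $\kappa_x=\sum_y\kappa_{xy}$. Then $(h(\sigma^x)-h(\tilde\sigma^x))^2\le\kappa_x\sum_y\varphi_y^2\kappa_{xy}$. By translation invariance,
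\begin{equation}\label{transport}
\E\sum_xg_x\big(h(\sigma^x)-h(\tilde\sigma^x)\big)^2\le\|\varphi\|_2^2\,\E[g_0\kappa_0^2].
\end{equation}
With common bells, $\kappa_x\le\|\sigma^x-\tilde\sigma^x\|_1$.

The variance of $F(\eta(t))$ is $\Var h_0(\eta(0))$ plus the mean sum of the squared jumps of the martingale $h_s(\eta(s))$. The first term is $\lesssim\|\varphi\|_2^2$, by the Efron--Stein inequality and \eqref{transport}. The jumps caused by annihilations contribute $\lesssim\|\varphi\|_2^2\int|\rho'|\le\|\varphi\|_2^2$. It remains to treat moves to empty sites.

For an occupied site $x$, let $\eta^x$ be $\eta$ without that particle, and put $G_x=h(\eta)-h(\eta^x)$. By \eqref{transport}, $W(s)=\E\sum_xG_x^2\le\|\varphi\|_2^2$. Follow $G_x$ along the path of the particle, setting it to $0$ when the particle is annihilated. When the particle moves to an empty site, $G_x$ and $h$ have the same jump. So the rate at which such moves add to the variance is at most
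$$
W'(s)+2\,\E\sum_x|G_xb_x|,
$$
where $b_x$ is the drift of $G_x$. Transitions that do not involve $x$ act in the same way on $\eta$ and $\eta^x$. Using $(\partial_s+\cl)h=0$ at both states, we get
$$
b_x=\sum_{\eta^x\to\sigma}(\mbox{rate})\big(h(\sigma)-h(\eta^x)\big)-\sum_{\eta\to\sigma}(\mbox{rate})\big(h(\sigma)-h(\eta^x)\big).
$$
The first sum is over jumps into $x$, and the second is over annihilations of the particle at $x$. In particular, $b_x=0$ if $x$ has no occupied neighbor.

We estimate $\E\sum_x|G_xb_x|$ by the Cauchy--Schwarz inequality and \eqref{transport}. Particles with a neighbor of the other type contribute $\lesssim\|\varphi\|_2^2|\rho'(s)|$. Those counted by $\tau_\ell$ contribute $\lesssim\|\varphi\|_2^2\tau_\ell(s)$.

In the remaining case $x$ has one neighbor, of the same type, and no third particle within distance $\ell$. Then $b_x$ compares two states that differ by one step of a single isolated particle. Couple the two copies of this particle as free random walks: run the coordinate in which they differ independently until it agrees, and run the other coordinates together. Use common bells for all other particles. Switch to common bells entirely when the copies meet, when time $c\ell$ has passed, when a copy leaves the ball of radius $\ell/4$ around $x$, or when another particle enters the ball of radius $\ell/2$. For small $c$, the last two events have probability $O(e^{-c\ell})$. The walks fail to meet with probability $O(\ell^{-1/2})$. Thus $\kappa_x\lesssim\ell^{-1/2}$, and this case contributes $\lesssim\|\varphi\|_2^2\ell^{-1/2}\pi(s)$. Integrating over $s$ completes the proof. $\Box$

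\subsection{Estimates over one dyadic time interval}

\begin{lem}\label{lem-tail}
For each $\delta>0$ there is $C_\delta$ such that, for $t\ge C_\delta$ and $k\ge\max(\rho(t),1/t)$,
$$
\ce(2t,40k)\le\delta\,\ce(t,k)+C_\delta V(2t)\,t^{-d/2}.
$$
\end{lem}

{\em Proof.} Fix $b\in[k,1/40]$ and a cover $\zeta$ with $H(\zeta|b)=\ch(t,b)$. Construct the fields $\xi^a$ and the function $m=m_{\zeta(t)}$ as in Section~\ref{sec-seq}. Run the $(b,\epsilon)$-dynamics, with removable set $\zeta\setminus(A\cup\xi^{2b})$. Let each $\xi^a$, $a\ge2b$, follow the $A$-bells and the birth bells. It remains Bernoulli, with density at most $2a$.

The number $|\zeta\setminus\xi^a|$ never increases. It decreases by one whenever a particle of $\zeta\setminus(A\cup\xi^a)$ is removed, and all these particles are removable. Therefore
$$
\av{\pr\{0\in\zeta\setminus(A\cup\xi^a)\}}\le\epsilon\,m(a),
$$
and the total number of removals per site is at most $m(2b)\le2\ch(t,b)$. By Lemma~\ref{lem-ent}(ii), $t\av{D(\zeta)}\lesssim\ch(t,b)\log(1/\epsilon)$.

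Split $\zeta$ into $A$, a part of $\xi^a$, and the rest. We have $\rho(s)\le a$ and $\E(\bar\xi^a_R-3a)_+\le\Var(\bar\xi^a_R)/a\lesssim R^{-d}$. So Lemma~\ref{lem-move}(ii) gives
$$
\av{m_{\zeta(s)}(10a)}\lesssim\av{\E(\bar A_R-\rho(s)-a)_+}+R^{-d}+\epsilon\,m(a)+R^2\av{D(\zeta)}.
$$
For $a=\lambda b$ choose $R=R_\lambda=\epsilon\sqrt t\,\lambda^{-1/(2d)}$. Since $\lambda\le t$, we have $R_\lambda\ge1$ when $t\ge\epsilon^{-4}$. Integrate against $da/a$, and use \eqref{seq} and the monotonicity of $\ch$ in time:
$$
\ch(2t,40b)\lesssim\epsilon\,\ch(t,b)+\int_2^{1/b}\Big[\av{\E(\bar A_{R_\lambda}-\rho(s)-\lambda b)_+}+R_\lambda^{-d}\Big]\frac{d\lambda}\lambda .
$$
Finally integrate over $b$. For fixed $\lambda$, the integral of the bracket over $b\le1/\lambda$ is $\lesssim V(2t)R_\lambda^{-d}/\lambda$. The last term thus contributes $\lesssim\epsilon^{-d}V(2t)t^{-d/2}\int_2^\infty\lambda^{-3/2}d\lambda$. Take $\epsilon$ small. $\Box$

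\medskip
The next lemma says that the two types cannot both be spread evenly while they keep avoiding each other.

\begin{lem}\label{lem-annih}
There is $c_0>0$ such that the following inequalities cannot all hold, for any time $s$, cover $\zeta$ and $R\ge1$. Here $\rho=\rho(s)>0$:
$$
\pr\{0\in\zeta\setminus A\}\le c_0\rho,\qquad R^2D(\zeta)\le c_0\rho,\qquad V(s)\le c_0\rho^2R^d,\qquad\gamma(1/\rho)D(\eta)\le c_0\rho^2 .
$$
\end{lem}

{\em Proof.} Suppose they all hold. Let $r$ be the smallest integer with $r^d\ge20/\rho$. The third inequality gives $r\le R$ if $c_0$ is small. Let $\Lambda$ be a translate of $\Lambda_R$ adjacent to $\Lambda_r$ and disjoint from it.

For $x\in\Lambda_r$ put $g_x=1/(1+|\zeta\cap\Lambda_r\setminus\{x\}|)$. Then $\sum_xg_x\zeta_x\le1$, and $g_x=1$ on the event $O=\{\zeta\cap\Lambda_r=\emptyset\}$. Apply Lemma~\ref{lem-move}(i) and average over $x$:
$$
\rho\,\pr(O)-C\sqrt{VR^{-d}}\le\E[\bar A(\Lambda);O]\le2r^{-d}+CR^2D(\zeta).
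$$
Hence $\pr(O)\le1/10+C\sqrt{c_0}$. By the first inequality, $\pr\{A\cap\Lambda_r=\emptyset\}\le1/5$ for small $c_0$. The same bound holds for $B$, by symmetry.

Choose a constant $n$ such that $|A\cap[-3r,3r]^d|\le n$ with probability at least $9/10$. With probability at least $1/2$ this event holds, $A$ meets $\Lambda_r$, and $B$ meets $\Lambda_r+(r,\ldots,r)$. Let $g$ be as in Lemma~\ref{lem-move}(iii), with radius $2r$. Summing over the position of the $A$-particle gives $|\Lambda_r||\Lambda_{2r}|\,\E[g\bar B_{2r}]\ge1/2$, so $\E[g\bar B_{2r}]\gtrsim\rho^2$. But $gB_0=0$, so that lemma gives $\E[g\bar B_{2r}]\lesssim\gamma(2r)D(\eta)\lesssim c_0\rho^2$. This is a contradiction for small $c_0$. $\Box$

\medskip
For $d=2$, Lemma~\ref{lem-tail} bounds the mass in dense regions by order $1/t$, which is not integrable. We improve this by a microscopic version of Tartar's div-curl argument \cite{Ta}; see \cite{FT} for its use in hydrodynamic limits.

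\begin{lem}\label{lem-drift}
Let $d=2$, $k\ge t^{-1/2}$ and $a=k^{1/200}\le1/20$. Suppose $\rho(t)\le k$, $V(2t)\le k^2t$ and $\mu(t,a)\le C'k^2/a$. Then $\mu(2t,10a)\lesssim k^2a^5$, with a constant that may depend on $C'$.
\end{lem}

{\em Proof.} Put $\vartheta=k^2/a\ge1/t$. Take $\xi\sim\nu_a$ attaining $\mu(t,a)$, and $\xi'\supset\xi$ with law $\nu_{2a}$. Let both follow the $A$-bells. Define
$$
\zeta=A\cup\xi,\qquad X=\zeta-\xi,\qquad J=j(\zeta)-j(\xi),
$$
and define $\zeta',X',J'$ in the same way from $\xi'$. Then $X'\le X\le A$, $\E X_0\lesssim\vartheta$, and $|J_x|\le X_x+X_{x+e_1}$.

The field $\zeta$ follows the $A$-bells, except that a ring may also delete one particle. The mean total number of deletions per site is $\lesssim\vartheta$. The Shannon entropy of $\xi$ is at most that of $\zeta$ plus that of $X$, which gives $H(\zeta(t)|a)\lesssim\vartheta\log t$. Lemma~\ref{lem-ent}(i), with $\lambda=2\log t$, gives $t\av{D(\zeta)}\lesssim\vartheta\log t$. The same bound holds for $\zeta'$.

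Let $R=t^{9/20}$ and $L=\lceil t^{7/10}\rceil$. Take a probability vector $\psi$ on $[-2R,2R]^2$ with $\psi\gtrsim R^{-2}$ on $\Lambda_R$, whose differences of order $n=0,1,2$ are $O(R^{-2-n})$. A hat denotes smoothing: $\hat\zeta(l)=\sum_y\psi_y\zeta_{y+le_1}$. We omit the argument when $l=0$.

{\em Step 1: the current is close to a function of the density.} Let
$$
G=\hat j(\zeta)-\hat\zeta(1-\hat\zeta)=\sum_{x,y}\psi_x\psi_y\,\zeta_x(\zeta_y-\zeta_{x+e_1}).
$$
Write $\E G^4=\sum_{x,y}\psi_x\psi_y\E[G^3\zeta_x(\zeta_y-\zeta_{x+e_1})]$. For $y\ne x$, the exchange of $y$ and $x+e_1$, denoted by a tilde, reverses the sign of $\zeta_x(\zeta_y-\zeta_{x+e_1})$ and changes $G$ by $O(R^{-2})$. We have
$$
G^3P-\tilde G^3\tilde P=\big(\sqrt P-\sqrt{\tilde P}\big)\big(G^3\sqrt P+\tilde G^3\sqrt{\tilde P}\big)+(G^3-\tilde G^3)\sqrt{P\tilde P}.
$$
Since $|G|\le1$, each such expectation is $\lesssim(R\sqrt D+R^{-2})(\E G^4)^{1/2}$. The terms with $y=x$ have total weight $O(R^{-2})$, so their sum obeys the same bound. Hence $\E G^4\lesssim R^2D(\zeta)+R^{-4}$. By H\"older's inequality,
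\begin{equation}\label{repl}
\av{\E\hat X|G|}\lesssim\vartheta^{3/4}\big(\vartheta\,t^{-1/10}\log t\big)^{1/4}\lesssim\vartheta\,t^{-1/50}.
\end{equation}
The same holds for the functions $G$ built from $\zeta'$, $\xi$ and $\xi'$, and with $\hat\xi-a$ or $\hat\xi'-2a$ in place of $G$.

{\em Step 2: a two-point function that is nearly constant.} Let
$$
\Psi(l)=\E\big[\hat J'\,\hat X(l+1)-\hat X'\,\hat J(l)\big].
$$
By \eqref{gen1} and translation invariance,
$$
\frac d{ds}\E[\hat X'\hat X(l)]=v\big(\Psi(l)-\Psi(l-1)\big)+O(\vartheta R^{-2})+O(\mbox{deletion rates}).
$$
The term $O(\vartheta R^{-2})$ includes the Laplacians and the simultaneous jumps of the two factors. Indeed, $\hat X'$ jumps at mean rate $O(\vartheta R^2)$, and all jumps are $O(R^{-2})$. Average over time and sum over $l$. Since $v>0$, we obtain
\begin{equation}\label{flat}
|\av{\Psi(l)-\Psi(0)}|\lesssim\vartheta LR^{-2}\lesssim\vartheta\,t^{-1/5},\qquad1\le l\le L.
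\end{equation}

{\em Step 3: its values at short and long distances.} In $\Psi(0)$ we replace $\hat X(1)$ by $\hat X$, at a cost $O(\vartheta/R)$. By \eqref{repl} we may replace $\hat J$ by $\hat X(1-\hat\zeta-\hat\xi)$, and similarly for $\hat J'$. What remains is $-\E[\hat X\hat X'(\hat\zeta'-\hat\zeta+\hat\xi'-\hat\xi)]$. Since $\zeta'\ge\zeta$ and $X\ge X'$,
$$
\av{\Psi(0)}\le-a\av{\E\hat X'^2}+C\vartheta\,t^{-1/50}.
$$
On the other hand, $|\Psi(l)|\lesssim\E[(\hat X'+\hat X'(1))(\hat A(l)+\hat A(l+1))]$. The average of $\hat A(l)$ over $1\le l\le L+1$ has mean at most $k$ and variance $\lesssim V/(LR)\le k^2t^{-3/20}$. So the average of $|\Psi(l)|$ is $\lesssim\vartheta k+\sqrt\vartheta\,kt^{-3/40}\le\vartheta(k+t^{-3/40})$. Combining this with \eqref{flat} and $t^{-1/2}\le k$, we get
$$
a\av{\E\hat X'^2}\lesssim\vartheta k^{1/25}=k^2a^7 .
$$

Finally, $\E(\bar\zeta'_R-5a)_+\lesssim\E\hat X'^2/a+e^{-caR^2}$. Lemma~\ref{lem-move}(ii) gives $\av{m_{\zeta'}(10a)}\lesssim k^2a^5+\vartheta t^{-1/10}\log t\lesssim k^2a^5$. Since $\zeta'\supset A$, this bounds $\mu(2t,10a)$. $\Box$

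\subsection{Proof of Theorem~\ref{th-main}(i)}

\begin{lem}\label{lem-zero}
As $t\to\infty$, $\rho(t)\to0$ and $\int_0^t\pi=o(t)$. In particular, $V(t)=o(t)$.
\end{lem}

{\em Proof.} Since $\pi\le2\rho$, only the first claim needs proof. Suppose $\rho(t)\downarrow\rho_\infty>0$. Choose $t_1$ with $\rho(t_1)-\rho_\infty<c_0\rho_\infty/2$. Let $\zeta$ start from $A(t_1)$ and follow the $A$-bells. The first inequality of Lemma~\ref{lem-annih} then holds at all later times.

We have $V(2t)\lesssim t$, so the third inequality holds on $[t,2t]$ with $R=K\sqrt t$ and $K$ large. By Lemma~\ref{lem-ent}(i) with $r=0$, the total integral of $D(\zeta)$ is bounded. Hence, among sufficiently many consecutive dyadic intervals, there is one where $R^2\av{D(\zeta)}$ is as small as we wish. By \eqref{ent} with $k=1/2$, $\av{D(\eta)}\lesssim t^{-1}\log t$. So all four inequalities hold at some time, a contradiction. $\Box$

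\medskip
{\em Proof of Theorem~\ref{th-main}(i).} We choose constants in this order: $C_1$ large, $\delta_1$ small, $k_0$ small, and $t_0$ large. Put $k(t)=k_0(t/t_0)^{-\alpha}$; we may assume $k(t)\ge t^{-\alpha}$. Both $k(t)t$ and $k(t)^2t^{d/2}$ are non-decreasing. We prove by induction that, for $t=2^nt_0$ and $k=k(t)$,
\begin{align*}
&\mbox{(a)}~~\rho(t)\le k, &&\mbox{(b)}~~\ce(t,k)\le C_1k^2,\\
&\mbox{(c)}~~H(\eta(t)|k)\le C_1k\log(2+kt), &&\mbox{(d)}~~V(2t)\le\delta_1k^2t^{d/2}.
\end{align*}

At $t=t_0$, statements (a) and (d) follow from Lemma~\ref{lem-zero}. Statement (c) holds because $H\le2\log(1/k_0)$. Statement (b) follows from Lemma~\ref{lem-tail}, at time $t_0/2$ and level $k_0/40$, with $\delta=k_0^2/2$.

Assume (a)--(d) up to time $t$, and note that $k/2\le k(2t)\le k$. By \eqref{ent},
\begin{equation}\label{dir}
t\av{D(\eta)}\lesssim C_1k\log(2+kt).
\end{equation}

{\em Statement (b) at $2t$.} By \eqref{conv} and monotonicity, $\ch(2t,k/2)\lesssim k+\ch(2t,80k)\lesssim k+\ce(2t,40k)/k$. So Lemma~\ref{lem-tail} gives
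$$
\ce(2t,k/2)\lesssim k^2+\ce(2t,40k)\le(1+\delta C_1+C_\delta\delta_1)k^2.
$$
The resulting bound is at most $C_1k^2/4$ if we take $\delta$ small, then $C_1$ large and $\delta_1$ small.

{\em Statement (c) at $2t$.} We use the last bound in \eqref{seq}, with $k/2$ in place of $k$. For $a\le4k$ we have $m_\eta(a)\le2k$. For $a>4k$, Lemma~\ref{lem-move}(ii) gives $m_\eta(a)\lesssim V/(aR^d)+R^2D(\eta)$, and we take $R=\epsilon\sqrt t\,(k/a)^{1/(2d)}$. It follows that, for $s\in[t,2t]$,
$$
H(\eta(s)|k)\lesssim k+\epsilon^{-d}\delta_1k+\epsilon^2tD(\eta(s)).
$$
Average over $s$, and use \eqref{dir}, \eqref{ent} and \eqref{level}:
$$
H(\eta(2t)|k(2t))\lesssim(1+\epsilon^{-d}\delta_1+\epsilon^2C_1)\,k\log(2+kt).
$$
This gives (c) if we take $\epsilon$ small, then $C_1$ large and $\delta_1$ small. From now on $C_1$ is fixed, and implied constants may depend on it.

{\em Statement (a) at $2t$.} Suppose $\rho(2t)>k/2$. By (b), there is a cover $\zeta$ at time $t$ with $H(\zeta|2k)\le C_1k$. Its density is $\lesssim k$. Run the $(2k,\epsilon)$-dynamics with all of $\zeta\setminus A$ removable. The number of removals per site is $\lesssim k$, so
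$$
\av{\pr\{0\in\zeta\setminus A\}}\lesssim\epsilon k,\qquad t\av{D(\zeta)}\lesssim k\log(1/\epsilon).
$$
Take $R=\epsilon\sqrt t$. Divide each left side in Lemma~\ref{lem-annih} by the corresponding right side, and average over time. The four averages are, up to constants, at most
$$
\epsilon,\qquad\epsilon^2\log(1/\epsilon),\qquad\epsilon^{-d}\delta_1,\qquad\gamma(2/k)\frac{\log(2+kt)}{kt}.
$$
Their sum is small for small $\epsilon$, then small $\delta_1$ and large $t_0$. (For $d=2$ we use $1/k\le kt$.) So the four inequalities hold together at some time, a contradiction.

{\em Statement (d) at $2t$.} Let $k\le b\le1$ and $R=\lceil b^{-1/d}\rceil$. Write $\E\bar A_{2R}^2=4\int_0^\infty\E(\bar A_{2R}-2a)_+\,da$. Bound the integrand by $k$ for $a\le2b$, and use \eqref{chern}, \eqref{conv} and (b) for $a>2b$. Averaging over translations in $\Lambda_R$, we find that at all times $s\ge t$,
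\begin{equation}\label{second}
\E[A_0\bar A(e_i+\Lambda_R)]\lesssim\E\bar A_{2R}^2\lesssim b^2 .
\end{equation}
So Lemma~\ref{lem-move}(i) gives $\pi(s)\lesssim b^2+b^{-2/d}D(\eta(s))$. Since (a) and (c) now hold at $2t$, \eqref{dir} also holds on $[2t,4t]$. Thus
\begin{equation}\label{pairs}
\int_{2t}^{4t}\pi\lesssim tb^2+b^{-2/d}k\log(2+kt),\qquad\mbox{where we take }b=k+t^{-\beta/2}.
\end{equation}

Let $d\ge3$. The right side is $\lesssim tk^2+t^{-1/4}+kt^{5/12}\log t$. As $k\le(t_0/t)^{3/4}$, its sum over dyadic $t\ge t_0$ is $\lesssim t_0$. By Lemma~\ref{lem-var}, $V(4t)\lesssim t_0$. This is below $\delta_1k_0^2t_0^{d/2}$ for large $t_0$.

Let $d=2$ and $a=k^{1/200}$. By \eqref{conv} and (b), $\mu(t,a)\le8C_1k^2/a$, so Lemma~\ref{lem-drift} applies. By \eqref{chern}, at all times $s\ge2t$,
\begin{equation}\label{dense}
\E(\bar A_R-20a)_+\lesssim k^2a^5\qquad\mbox{for }R\ge1/a.
\end{equation}
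The same holds for $B$. Take $\ell=a^{-2/5}$. To bound $\tau_\ell$, fix the positions of the pair and of the third particle. Use Lemma~\ref{lem-move}(i) to spread the third particle over a nearby box of side $1/a$ that avoids the pair, with $g$ the indicator of the pair. By \eqref{dense},
$$
\tau_\ell\lesssim\ell^2\big(a\pi+k^2a^5+a^{-2}D(\eta)\big).
$$
Together with \eqref{pairs} and \eqref{dir}, this gives
$$
\int_{2t}^{4t}\big[\ell^{-1/2}\pi+\tau_\ell\big]\lesssim a^{1/5}(tk^2+\log t)=k^{1/1000}(k_0^2t_0+\log t).
$$
Apply Lemma~\ref{lem-var} at any time $t'\le4t$, with this choice of $\ell$ on each dyadic interval. We use $\ell=1$ before time $2t_0$, which costs $o(t_0)$. We also use $\ell=1$ where the chosen value exceeds $t'-s$, which costs $O(1)$ because $\ell\pi\lesssim1$. Summing over the dyadic intervals,
$$
V(4t)\lesssim o(t_0)+k_0^{1/1000}(k_0^2t_0+\log t_0).
$$
This is below $\delta_1k_0^2t_0$ for small $k_0$ and large $t_0$. The induction is complete. Statement (a), and the two bounds on $V(4t)$, which do not depend on $t$, prove part (i). $\Box$

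\subsection{Proof of Lemma~\ref{lem-pair}}

Constants may now depend on $k_0$ and $t_0$, so $k\asymp t^{-\alpha}$. It suffices to consider the dyadic intervals $[2t,4t]$ above. For $d\ge3$ the claim follows from \eqref{pairs}.

For $d=2$, apply Lemma~\ref{lem-move}(iii) with $R=\lceil k^{-1/2}\rceil$, $a=k^{1/200}$ and $n=40a(3R)^2$. Averaging over translations and using \eqref{dense}, we have
$$
\E[A_0-g]\lesssim\E[\bar A_{3R};\,\bar A_{3R}>40a]\lesssim k^2.
$$
With \eqref{second} for $b=k$, this gives $\pi\lesssim k^2+(a/k)D(\eta)\log t$. By \eqref{dir}, the time average is $\lesssim t^{-1}(1+a\log^2t)\lesssim t^{-1}$. $\Box$

\section{Lower bound}\label{sec-lower}

\subsection{Proof of Theorem~\ref{th-main}(ii) for $d\le4$}\label{sec-fluct}

Here we work on $\Z^d$. We show that the initial fluctuations of the charge persist.

\begin{lem}\label{lem-fluct}
Let $\chi=\max\{\frac12,\frac{d+3}2-2\beta\}$. Then $\rho(t)\gtrsim t^{-\chi/2-(d-1)/4}$ for $t\ge2$.
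\end{lem}

For $d\le4$ we have $\chi=1/2$, so this is Theorem~\ref{th-main}(ii). For $d\ge5$ it gives the preliminary bound
\begin{equation}\label{prelim}
\rho(t)\gtrsim t^{11/10-d/2}.
\end{equation}

{\em Proof.} Let $S_x(s)=\E[\eta_x(s)\eta_0(0)]$. Couple the initial states with $\eta_0=1$ and $\eta_0=-1$ by common bells. This shows that $S\ge0$ and $\sum_xS_x=2\rho_0$, and that $S$ has exponential tails on bounded time intervals. Summing \eqref{gen2} over $x_1$ removes the terms with $v$. So the marginal of $S$ in $(x_2,\ldots,x_d)$ solves a lattice heat equation, and $\sum_x|x_i|S_x(s)\lesssim\sqrt s$ for $i\ge2$.

Fix a smooth compactly supported function $\psi\ge0$ with $\psi(0)>0$. Let $R=Kt^\chi$, with $K$ large. For $1\le W\le R$ put
$$
\varphi(x)=\psi(x_1/R)\prod_{i\ge2}\psi(x_i/W),\qquad Y(s)=\|\varphi\|_2^{-1}\sum_x\varphi(x-vse_1)\,\eta_x(s).
$$
Then $\E Y(s)=0$, $\|Y(s)\|_2\lesssim1$ by Theorem~\ref{th-main}(i), and $\|Y(0)\|_4\lesssim1$. The function
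$$
\kappa_W(z)=\sum_n\psi\Big(\frac{n+z}W\Big)\psi\Big(\frac nW\Big)\Big/\sum_n\psi\Big(\frac nW\Big)^2
$$
is bounded, and $|\kappa_W(z)-1|\lesssim|z|/W$. Therefore
\begin{equation}\label{cov}
\E[Y(s)Y(0)]=\sum_xS_x(s)\,\kappa_R(x_1-vs)\prod_{i\ge2}\kappa_W(x_i)=Q(s)+O(\sqrt s/W),
\end{equation}
where $Q(s)=\sum_xS_x(s)\kappa_R(x_1-vs)$. Since $Q$ does not depend on $W$, we may use a different $W$ at each time scale.

For $1\le s\le t/2$, choose $W=M\sqrt s$ with $M=(R/s^\chi)^{1/(2d)}$. Decompose $Y(2s)-Y(s)$ by \eqref{gen2}. The linear terms involve only second differences of $\varphi$, so their $L^2$ norm is $\lesssim s/W^2$, by the bound on $V$. The martingale has $L^2$ norm $\lesssim\sqrt s/W$. By Lemma~\ref{lem-pair}, the term with $w$ has $L^1$ norm
$$
\lesssim s^{1-\beta}(W^{d-1}/R)^{1/2}\le M^{(d-1)/2}(s^\chi/R)^{1/2}\le1/M.
$$
Thus $\|Y(2s)-Y(s)\|_1\lesssim1/M$. Now use \eqref{cov} and H\"older's inequality in the form
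\begin{equation}\label{hold}
|\E[ZY(0)]|\le\|Z\|_1^{1/2}\|Z\|_2^{1/2}\|Y(0)\|_4 .
\end{equation}
We obtain $|Q(2s)-Q(s)|\lesssim M^{-1/2}=(s^\chi/R)^{1/(4d)}$.

Sum this over $s=t/2,t/4,\ldots$, down to $s\in[1,2)$, where $Q(s)=2\rho_0+O(1/R)$. This gives $Q(t)=2\rho_0+O(K^{-1/(4d)})$. Finally take $W=K\sqrt t$. For a large constant $K$, \eqref{cov} gives $\E[Y(t)Y(0)]\ge\rho_0$, and so $\|Y(t)\|_1\gtrsim1$ by \eqref{hold}. But $\|Y(t)\|_1\lesssim\rho(t)(RW^{d-1})^{1/2}$. $\Box$

\subsection{Proof of Theorem~\ref{th-main}(ii) for $d\ge5$}

We return to the torus. Fix a time $s$ and a level $k\ge4\rho(s)$. Apply the coupling of Section~\ref{sec-seq} to $\eta(s)$, and let $\xi$ be the $B$-layer of $\xi^k$. Since the $A$-layer comes first in the order, $\xi$ is independent of $A(s)$. Let $\xi$ follow the $B$-bells, and let $\zeta$ start from $A(s)$ and follow the $A$-bells. These two processes are independent.

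At each later annihilation, either a particle of $\zeta$ is adjacent to a particle of $\xi$ across the ringing edge, or $|B\setminus\xi|$ decreases by one. By Lemma~\ref{lem-move}(ii) and the bound on $V$, for $s'>s$,
\begin{equation}\label{loss}
\rho(s)-\rho(s')\le Ck(s'-s)\rho(s)+m_{\eta(s)}(k),\qquad m_{\eta(s)}(k)\lesssim\frac1{kR^d}+R^2D(\eta(s)).
\end{equation}

Fix $\lambda\in(1,2)$ and $\epsilon\in(0,1)$. Put $t_n=\lambda^n$, $x_n=\rho(t_n)$ and $y_n=t_nx_n$. The sequence $y_n$ is bounded, by part (i). We have $H(\eta(t_n)|x_n)\lesssim x_n\log(1/x_n)$. So by \eqref{ent} and \eqref{prelim}, there is $s\in[t_n,t_{n+1}]$ with $D(\eta(s))\le C_\lambda x_nt_n^{-1}\log t_n$. Apply \eqref{loss} at this $s$, with
$$
s'=t_{n+2},\qquad k=4\max(x_n,\epsilon/t_n),\qquad R^2=t_n^{1-1/(10d)}.
$$
By \eqref{prelim}, $1/(kR^d)\lesssim\epsilon^{-1}t_n^{-1/20}x_n$. Hence, for all large $n$,
\begin{equation}\label{rec}
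x_{n+2}\ge\big[1-C(\lambda-1)\max(y_n,\epsilon)\big]x_{n+1}-t_n^{-c}x_n,
\end{equation}
where $C$ and $c$ do not depend on $\lambda$ or $\epsilon$.

Choose $\lambda$ so close to $1$ that the bracket is at least $1/2$ and $\lambda^{d/2}<4$. By \eqref{prelim}, $x_{n+1}\ge x_n/4$ for infinitely many $n$. By \eqref{rec}, this inequality then holds for all large $n$. In particular, $y_{n+1}\ge y_n/4$.

Now choose $\epsilon$ with $C\epsilon<1/2$. For large $n$, \eqref{rec} shows that $y_n\le\epsilon$ implies $y_{n+2}\ge y_{n+1}$. If instead $y_n>\epsilon$, then $y_{n+2}\ge\epsilon/16$. So $y_{n+2}\ge\min(y_{n+1},\epsilon/16)$ for all large $n$, and $y_n$ is bounded away from zero. Since $\rho$ is non-increasing, $\rho(t)\gtrsim1/t$. $\Box$

\section{Discussion and open questions}\label{sec-disc}

The general plan of comparing the density with the charge fluctuations in a box of diffusive size is that of Bramson and Lebowitz \cite{BL}. In \cite{BL,Be1,Be2,BCP} these fluctuations are computed from the system without annihilation, by independence or by the stirring construction. This works because the charge satisfies a linear equation. With drift and exclusion, the term $w$ in \eqref{gen2} prevents it. Lemma~\ref{lem-var} takes the place of that computation, and the covers take the place of random walk estimates. Since the Bernoulli measures are stationary, the drift adds no term to the entropy balance of a cover. This is why no smallness assumption on the drift is needed.

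We have assumed that the drift points along a coordinate axis. This is used only in Lemmas~\ref{lem-drift} and~\ref{lem-fluct}. It excludes, for example, the ``NE model'' that was also simulated in \cite{IKR}. The prediction for $d=1$, where the nonlinear term dominates, is not treated here.

A natural next question is whether $t^\alpha\rho(t)$ converges. For $d=3$ we expect the same Gaussian scaling limit as for independent walks. For $d=2$ we expect the limit to solve the nonlinear equation of Section~1.1, so that the drift changes the limiting constant although it leaves the order $t^{-1/2}$ unchanged.

\begin{thebibliography}{99}

\bibitem{BS} Y.~Baryshnikov and A.~L.~Stolyar. Multi-floor generalization of TASEP. arXiv:2603.13610, 2026.

\bibitem{Be1} V.~Belitsky. Asymptotic upper bound of density for two-particle annihilating exclusion. {\em J. Stat. Phys.}, 73, 1993.

\bibitem{Be2} V.~Belitsky. Asymptotic behavior of the density for two-particle annihilating exclusion. {\em J. Stat. Phys.}, 78, 1995.

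\bibitem{BCP} L.~Bertini, N.~Cancrini, and G.~Posta. Quantitative ergodicity for the symmetric exclusion process with stationary initial data. arXiv:2101.02487, 2021.

\bibitem{BL} M.~Bramson and J.~L.~Lebowitz. Asymptotic behavior of densities for two-particle annihilating random walks. {\em J. Stat. Phys.}, 62:297--372, 1991.

\bibitem{Dy} F.~J.~Dyson. Ground-state energy of a hard-sphere gas. {\em Phys. Rev.}, 106:20--26, 1957.

\bibitem{FT} J.~Fritz and B.~T\'oth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. {\em Comm. Math. Phys.}, 249:1--27, 2004.

\bibitem{GPV} M.~Z.~Guo, G.~C.~Papanicolaou, and S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. {\em Comm. Math. Phys.}, 118:31--59, 1988.

\bibitem{IKR} I.~Ispolatov, P.~L.~Krapivsky, and S.~Redner. Kinetics of $A+B\to0$ with driven diffusive motion. {\em Phys. Rev. E}, 52:2540, 1995. arXiv:cond-mat/9504007.

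\bibitem{J} S.~A.~Janowsky. Asymptotic behavior of $A+B\to$ inert for particles with a drift. {\em Phys. Rev. E}, 51:1858, 1995.

\bibitem{Lig} T.~M.~Liggett. {\em Interacting Particle Systems}. Springer, 1985.

\bibitem{Ma} K.~Marton. Bounding $\bar d$-distance by informational divergence: a method to prove measure concentration. {\em Ann. Probab.}, 24:857--866, 1996.

\bibitem{PT} S.-C.~Park and F.~Thompson. Effective hardcore exclusion without exclusion: two-species pair annihilation revisited. arXiv:2608.30630, 2026.

\bibitem{Ta} L.~Tartar. Compensated compactness and applications to partial differential equations. In {\em Nonlinear Analysis and Mechanics: Heriot-Watt Symposium, Vol.~IV}. Pitman, 1979.

\bibitem{Yau} H.-T.~Yau. $(\log t)^{2/3}$ law of the two dimensional asymmetric simple exclusion process. {\em Ann. of Math.}, 159:377--405, 2004.

\end{thebibliography}

\end{document}
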